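# Semi-parametric efficiency bounds for high-dimensional regression at every level of sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic minimax variance for a linear functional $\xi^T\beta$ in linear regression with Gaussian design, when $p/n\to\infty$, the signal strength is bounded and the worst possible sub-direction is sparse. The sparsity $d$ of $\beta$ may be any number between $1$ and $p$, and the errors may have any density with finite Fisher information. The efficiency bound is the Cramér–Rao bound for the error law convolved with a normal law, whose variance is determined by $d\log(ep/d)/n$. For standard normal errors and signal strength at most $A$, it equals the classical bound multiplied by $\min\{1+A,(ep/d)^{2d/n}\}$. One estimator attains the bound without knowledge of the sparsity, the error density or the design covariance. We also treat arbitrary bounded parameter sets, for which the variance of the added normal law is the minimax prediction error.

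## 1. Introduction

De-biasing methods estimate low-dimensional features of a high-dimensional regression at the rate $n^{-1/2}$. Once this rate is available, one would like to know the smallest possible variance.

Suppose that we observe $Y=X\beta+\varepsilon$, where the $n$ rows of $X$ are independent $\mathcal N_p(0,\Sigma)$ vectors and $\beta$ has at most $d$ non-zero entries. Let $\Theta=\Sigma^{-1}$, and let $\theta=\xi^T\beta$ be the parameter of interest. Janková and van de Geer (2018, Theorem 3) proved that the de-sparsified Lasso has variance $(\xi^T\Theta\xi+o(1))/n$, and that no strongly asymptotically unbiased estimator does better. They assume standard normal errors, $d=o(\sqrt n/\log p)$, bounded $\|\beta\|_2$ and $\|\xi\|_1$, and sparsity of $\Theta\xi$ and of the columns of $\Theta$.

When $\Sigma$ is known or $\Theta\xi$ is very sparse, much less is needed of $\beta$. The classical variance remains attainable for $d=o(n/\log p)$ (Bellec and Zhang, 2022). For a single coefficient, the rate $n^{-1/2}$ remains attainable with no sparsity of $\beta$ at all (Bradic, Fan and Zhu, 2022).

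These results leave two questions. What is the efficiency bound when $\beta$ cannot be estimated consistently? And what is it in the semi-parametric model where the error law is unknown? We answer both with one formula.

## 2. Our contributions

Let $J(s)$ be the Fisher information for location of the error law convolved with $\mathcal N(0,s)$. Assume $\beta^T\Sigma\beta\le A$, and let $r_n^*$ be the largest $r\in[0,A]$ such that
$$\frac12\int_0^r J(s)\,ds\le\frac{d\log(ep/d)}{n}.$$
Our main result, Theorem 1, shows that the efficiency bound is
$$\frac{\xi^T\Theta\xi}{n\,J(r_n^*)}.\tag{1}$$
The lower bound holds for all estimators, without any unbiasedness requirement. The estimator attaining it uses neither $d$ nor the error density, and the errors need not have any moments. In particular, the classical bound $\xi^T\Theta\xi/(nJ(0))$ is uniformly attainable if and only if $d\log(ep/d)=o(n)$.

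Formula (1) is an instance of a result that does not involve sparsity. Theorem 2 shows that, for any bounded parameter set and known $\Sigma$, the efficiency bound has the form (1) with $r_n^*$ replaced by the minimax prediction error. The part of the signal that cannot be predicted therefore costs exactly as much as independent normal noise of the same variance.

## 3. Relation to prior work

For normal errors, Javanmard and Montanari (2018) and Bellec and Zhang (2022) extended the range of $d$ in which the classical variance is attained. Van de Geer (2019) showed that a smaller variance is possible if $\Theta\xi$ is dense. Cai and Guo (2017), Bradic, Fan and Zhu (2022) and Xie and Huang (2026) study minimax rates, without exact constants.

It is known that a non-vanishing prediction error inflates the variance of particular estimators; see Wager et al. (2016) and Bellec and Zhang (2023). When $p\asymp n$, the Fisher information of a normally smoothed error law appears in the theory of M-estimators (Bean et al., 2013; Donoho and Montanari, 2016). In the same regime, Reeves and Pfister (2019) and Barbier et al. (2019) compute Bayes risks for priors with independent coordinates. For normal errors and binary signals, the equation defining $r_n^*$ is the all-or-nothing threshold of Reeves, Xu and Zadik (2019); Luneau, Barbier and Macris (2020) treat other observation laws. To our knowledge, neither the minimax bound (1) nor its version for arbitrary parameter sets was previously available.

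Our proofs borrow several ideas. The analysis of one new observation through the Gaussian behaviour of its projections follows Reeves and Pfister (2019). The predictor starts from the sequential mixtures of Yang and Barron (1999). The least favourable prior is a sparse superposition code, decoded successively as in Joseph and Barron (2014). The zero–one law in Section 7 is in the spirit of the blowing-up method of Ahlswede, Gács and Körner (1976). The estimator builds on the adaptive one-step constructions of Bickel (1982) and Schick (1986), and estimates the sub-direction by the method of Cai, Liu and Luo (2011).

## 4. Organization of the paper

Section 6 defines the quantities entering the bounds, and Section 7 contains results on the prediction error. Section 8 presents the estimator and the main theorem. Section 9 treats general parameter sets, and Section 10 concludes. The proofs are in Sections 11–14.

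## 5. Notation

We write $\|b\|_\Sigma^2=b^T\Sigma b$, $\xi^\perp=\{b:\xi^Tb=0\}$, and $\|b\|_0$ for the number of non-zero entries of $b$. For a matrix, $\|\cdot\|_\infty$ is the largest absolute entry. Scalar functions act on vectors entrywise. The letters $H$ and $I$ denote entropy and mutual information, and $G$ is a standard normal variable.

The error density $f$ and the positive constants $A$ and $\Lambda$ are fixed. All other model quantities may depend on $n$. Constants $C$ may depend on $f,A,\Lambda$, and asymptotic statements are uniform over the parameter set under consideration. Estimators may be randomized. We ignore the rounding of sample sizes.

## 6. Smoothed Fisher information and prediction error

**(A1)** We observe independent pairs $(x_i,y_i)$ with $y_i=x_i^T\beta+\varepsilon_i$. Here $x_i\sim\mathcal N_p(0,\Sigma)$, with $\Sigma$ non-singular, and $\varepsilon_i$ is independent of $x_i$. The error density $f$ is absolutely continuous and $\int (f')^2/f<\infty$.

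Let $f_s$ be the density of $\varepsilon_1+\sqrt s\,G$, and put
$$\psi_s=-f_s'/f_s,\qquad J(s)=\int\psi_s^2f_s,\qquad M(s)=\frac12\int_0^sJ(t)\,dt.$$

**Lemma 1.** *The function $J$ is positive, continuous and strictly decreasing on $[0,\infty)$. Moreover,*
$$J(s)=\sup_{\varphi\in C_c^1}\int(2\varphi'-\varphi^2)f_s,\qquad M(s)=I(G;\varepsilon_1+\sqrt s\,G).$$

**Definition 1.** The *minimax prediction error* $r(m,\mathcal K)$ of a set $\mathcal K\subset\mathbb R^p$ is the infimum of all $r$ for which some estimator based on $m$ observations satisfies
$$\inf_{\beta\in\mathcal K}P_\beta\big(\|\hat\beta-\beta\|_\Sigma^2\le r\big)\ge1/2.$$
This estimator may use $f$ and $\Sigma$.

Following Janková and van de Geer (2018), we call $u=\Theta\xi/(\xi^T\Theta\xi)$ the *worst possible sub-direction*. We put $\tau^2=\|u\|_\Sigma^2=1/(\xi^T\Theta\xi)$. The sparse model is
$$\mathcal B(d,A)=\{\beta:\|\beta\|_0\le d,\ \|\beta\|_\Sigma^2\le A\}.$$

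## 7. Sharp bounds for the prediction error

The first result shows that the level $1/2$ in Definition 1 is immaterial.

**Proposition 1 (zero–one law).** *Assume (A1), and let $\mathcal K\subset\{\|\beta\|_\Sigma^2\le A\}$. Suppose that an estimator based on $n$ observations satisfies $P_\beta(\|\hat\beta-\beta\|_\Sigma^2\le r)\ge n^{-2/3}$ on $\mathcal K$. Then, for each fixed $\eta>0$, some estimator based on $(1+\eta)n$ observations satisfies $P_\beta(\|\hat\beta-\beta\|_\Sigma^2\le r+\eta)\to1$ on $\mathcal K$.*

The next result gives a predictor that uses neither $f$ nor $\Sigma$.

**Proposition 2.** *Suppose that we have $(1-o(1))n$ observations from (A1), with error density $f_v$ for some $v=o(1)$. Let the eigenvalues of $\Sigma$ lie in $[1/\Lambda,\Lambda]$. Let $\beta$ and the finite sets $\mathcal N_1,\dots,\mathcal N_n$ lie in the Euclidean ball of fixed radius $R$. There is an estimator depending only on the data, these sets, $R$ and $\Lambda$, such that $\|\hat\beta\|_2\le\Lambda R$ and*
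$$\|\hat\beta-\beta\|_\Sigma^2\le\|\beta\|_\Sigma^2+o_P(1).$$
*If one of the sets satisfies $\operatorname{dist}(\beta,\mathcal N_j)=o(1)$ and $\log|\mathcal N_j|\le(\kappa+o(1))n$, then also*
$$M(\|\hat\beta-\beta\|_\Sigma^2)\le\kappa+o_P(1).$$

For the sparse model this cannot be improved.

**Proposition 3.** *Assume (A1), with the eigenvalues of $\Sigma$ in $[1/\Lambda,\Lambda]$. Suppose that $d\to\infty$, $p/d\to\infty$ and $d\log(p/d)/n\to\kappa\in(0,\infty)$. If $0<a<A$ and $M(a)<\kappa$, then*
$$\liminf_{n\to\infty}r(n,\mathcal B(d,A))\ge a.$$

## 8. The one-step estimator

### 8.1. Methodology

Choose an integer $F$ and a number $\omega\to\infty$ with $2\le F\le\omega\le\log n$, and put $\lambda_m=\omega\sqrt{m\log(np)}$. Split the sample into $F+2$ equal parts. The last $F$ parts are called *folds*. Together they form the *main sample*, of size $N=Fn/(F+2)$. Where a step below is undefined, its output is chosen arbitrarily.

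*Step 1: the sub-direction.* If $\Sigma$ is known, let $\hat u=u$. Otherwise let $\hat\Sigma$ be the Gram matrix of the first part, and let $\hat z$ minimize $\|z\|_1$ subject to
$$\|\hat\Sigma z-\xi\|_\infty\le\lambda^0:=C_\Lambda\sqrt{F\log p/n},$$
where $C_\Lambda$ is a sufficiently large constant. Put $\hat u=\hat z/(\xi^T\hat z)$. In both cases $\xi^T\hat u=1$. The accuracy that we need is
$$\|\hat u-u\|_1\le\omega^{-2}\{\log(np)\}^{-1/2}.\tag{2}$$
We write $\hat D_i=x_i^T\hat u$.

*Step 2: an initial estimator.* Let $\rho(z)=\sqrt{1+z^2}$. On the second part, of size $m$, minimize
$$\sum_i\rho(y_i-t\hat D_i-x_i^Tb)+\lambda_m\|b\|_1\quad\text{over }t\in\mathbb R,\ b\in\xi^\perp.\tag{3}$$
Call the minimizing value of $t$ the initial estimator $\tilde\theta$.

*Step 3: prediction.* The nuisance parameter is
$$\gamma=\beta-\tilde\theta\hat u-(\theta-\tilde\theta)u\in\xi^\perp.$$
For each fold $k$, compute an estimator $\hat\gamma_k\in\xi^\perp$ of $\gamma$ from the other folds, using the same rule for every $k$. It may use those folds only through the responses $y_i-\tilde\theta\hat D_i$ and the values $x_i^Tb$, $b\in\xi^\perp$. In the sparse model we use Proposition 2. For $i$ in fold $k$, put
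$$\hat e_i=y_i-\tilde\theta\hat D_i-x_i^T\hat\gamma_k.$$

*Step 4: the score.* Fix a sequence $\varphi_1=0,\varphi_2,\dots$ that is dense in $C_c^1$ for the norm $\|\varphi\|_\infty+\|\varphi'\|_\infty$, with $\varphi_l$ of norm at most $l$. On each fold, choose the $l\le\log n$ that maximizes $\sum_i(2\varphi_l'-\varphi_l^2)(\hat e_i)$. With these choices, put $w_i^0=\varphi_l(\hat e_i)$, and let $\hat a$ be the average of $\varphi_l'(\hat e_i)$ over the main sample.

*Step 5: the correction.* On the main sample, let $\hat b$ minimize $\frac12\|w^0-Xb\|_2^2+\lambda_N\|b\|_1$ over $b\in\xi^\perp$. Put $w=w^0-X\hat b$ and
$$\hat T=\tilde\theta+\frac{\hat D^Tw}{\hat a\|\hat D\|_2^2},\qquad\hat\sigma^2=\frac{n\|w\|_2^2}{N\hat a^2\|\hat D\|_2^2}.$$

The predictors $\hat\gamma_k$ may be inconsistent, so the usual argument for combining cross-fitted folds does not apply. The restriction in Step 3 replaces it, by making $w$ nearly independent of $Xu$.

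### 8.2. Asymptotic normality and unbiasedness

**Proposition 4.** *Assume (A1), $\|\Sigma\|_\infty=O(1)$, $\tau\asymp1$ and $\|\beta\|_\Sigma=O(1)$. Suppose that (2) holds with probability at least $1-n^{-2}$. Suppose also that $\|\hat\gamma_k\|_\Sigma=O(1)$ and $\|\hat\gamma_k-\gamma\|_\Sigma^2\le r+o_P(1)$ for a bounded sequence $r$. Put $V=(1+2/F)\,\xi^T\Theta\xi/J(r)$. Then*
$$\sqrt n(\hat T-\theta)/\hat\sigma\rightsquigarrow\mathcal N(0,1),\qquad\hat\sigma^2\le V+o_P(1).$$
*Moreover, a truncated version $\bar T$ of $\hat T$ satisfies*
$$\sqrt n(\mathbb E\bar T-\theta)\to0,\qquad n\mathbb E(\bar T-\theta)^2\le V+o(1).$$
*The truncation may depend on $f$.*

### 8.3. Main results for the sparse model

We consider the following conditions.

**(A2)** The eigenvalues of $\Sigma$ lie in $[1/\Lambda,\Lambda]$, and $\|\xi\|_2=1$. Further, $p\ge n$, $\log p=o(n)$, and either $p/n\to\infty$ or $d=o(n)$.

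**(A3)** $\|\Theta\xi\|_0\le d$ and $\|\Theta\xi\|_0=o(n/\log p)$.

**(A4)** Either $\Sigma$ is known, or $\|\Theta\xi\|_0\le s_0$ for a known sequence $s_0=o(\sqrt n/\log p)$.

Define
$$\kappa_n=\frac{d\log(ep/d)}n,\qquad r_n^*=\max\{r\in[0,A]:M(r)\le\kappa_n\},\qquad V_n=\frac{\xi^T\Theta\xi}{J(r_n^*)}.$$

**Theorem 1.** *Assume (A1) and (A2), and let $1\le d\le p$.*

*(a) Assume (A3). For every $\delta>0$ there is $c<\infty$ such that, for large $n$, every estimator $T$ satisfies*
$$\sup_{\beta\in\mathcal B(d,A)}\mathbb E_\beta\min\{n(T-\xi^T\beta)^2,c\}\ge(1-\delta)V_n.$$
*This includes estimators that use $f$, $\Sigma$ and $d$.*

*(b) Assume (A4). The estimator of Section 8.1 can be constructed without using $f$ or $d$ so that, uniformly on $\mathcal B(d,A)$,*
$$\sqrt n(\hat T-\xi^T\beta)/\hat\sigma\rightsquigarrow\mathcal N(0,1),\qquad\hat\sigma^2\le V_n+o_P(1).$$
*Its truncated version has bias $o(n^{-1/2})$ and variance at most $(V_n+o(1))/n$.*

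*(c) Under (A3) and (A4),*
$$\inf_T\sup_{\beta\in\mathcal B(d,A)}n\mathbb E_\beta(T-\xi^T\beta)^2=V_n+o(1).$$

For $\mathcal N(0,\sigma^2)$ errors we have $J(s)=1/(\sigma^2+s)$ and $M(s)=\frac12\log(1+s/\sigma^2)$, which gives a closed form.

**Corollary 1.** *Under (A1)–(A4) with $\mathcal N(0,\sigma^2)$ errors,*
$$\inf_T\sup_{\beta\in\mathcal B(d,A)}n\mathbb E_\beta(T-\xi^T\beta)^2=\xi^T\Theta\xi\,\min\Big\{\sigma^2+A,\ \sigma^2\Big(\frac{ep}d\Big)^{2d/n}\Big\}+o(1).$$

### 8.4. Discussion of the conditions

Compared with Theorem 3 of Janková and van de Geer (2018), we have removed the restriction on $d$, the normality of the errors, the bound on $\|\xi\|_1$, the sparsity of the columns of $\Theta$, and the unbiasedness of competing estimators. We have added an upper eigenvalue bound and the condition $p\ge n$. Since the bias of $\bar T$ is uniformly $o(n^{-1/2})$, this estimator is strongly asymptotically unbiased in their sense.

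Their lower bound concerns one point, whereas ours is a minimax bound. The local minimax form of the classical bound is the case $\mathcal K=\{\beta_0\}$ of Theorem 2 below. That case also shows that the extra factor in (1) cannot be detected by perturbing a single known point.

Some condition such as (A3) is needed for the lower bound, by the examples of van de Geer (2019). Some condition such as (A4) is needed for the upper bound. When $\Sigma$ is unknown and both sparsities are of larger order than $\sqrt n/\log p$, the rate $n^{-1/2}$ can be lost (Cai and Guo, 2017; Javanmard and Montanari, 2018).

## 9. Bounds for general models

We now take $f$ and $\Sigma$ as known, and impose no condition on $p$ or on the eigenvalues of $\Sigma$. Normalize $\xi$ so that $\xi^T\Theta\xi=1$. For a non-empty set $\mathcal K$, put
$$\mathcal K(c)=\{\beta+tu/\sqrt n:\beta\in\mathcal K,\ |t|\le c\}.$$

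**Theorem 2.** *Assume (A1). Let $\mathcal K\subset\{\|\beta\|_\Sigma^2\le A\}$ be arbitrary, and fix $\delta\in(0,1)$.*

*(a) There is $c=c(\delta,f,A)$ such that, for large $n$,*
$$\inf_T\sup_{\beta\in\mathcal K(c)}\mathbb E_\beta\min\{n(T-\xi^T\beta)^2,4c^2\}\ge\frac{1-\delta}{J\big(r((1+\delta)n,\mathcal K)\big)}.$$

*(b) For each fixed $c$ and large $n$,*
$$\inf_T\sup_{\beta\in\mathcal K(c)}n\mathbb E_\beta(T-\xi^T\beta)^2\le\frac{1+\delta}{J\big(r((1-\delta)n,\mathcal K)\big)}.$$

The two bounds agree up to an arbitrarily small relative change in the sample size. The theorem covers weakly sparse, group sparse and low-rank models, as well as the regime $d\asymp p\asymp n$ excluded by (A2).

## 10. Conclusions

The classical efficiency bound is the correct one exactly when the nuisance parameter can be estimated consistently. Otherwise the error law has to be smoothed by a normal law whose variance is the minimax prediction error. In the sparse model this variance is explicit, and not knowing the error density or the sparsity costs nothing to first order.

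*Extensions.* We do not obtain a closed form when $d\asymp p\asymp n$, and we do not determine the bound when (A3) fails. The proofs use the normality of the design. Finally, the predictor in Proposition 2 takes exponential time, and we make no claim about the best variance attainable in polynomial time.

## 11. Proofs for Section 6 and preliminary results

**Proof of Lemma 1.** Let $\zeta\sim f_s$ and $Z=\zeta+\sqrt t\,G$. Differentiation of the convolution and integration by parts give
$$\mathbb E[\psi_s(\zeta)\mid Z]=\psi_{s+t}(Z),\qquad\mathbb E[G\mid Z]=\sqrt t\,\psi_{s+t}(Z),\qquad\mathbb E\varphi'(\zeta)=\mathbb E\varphi(\zeta)\psi_s(\zeta),\tag{4}$$
for bounded $\varphi$ with bounded derivative. The last identity gives the variational formula, so $J$ is lower semi-continuous. Stam's (1959) inequality $1/J(s+t)\ge1/J(s)+t$ shows that $J$ is strictly decreasing, and hence positive. These two facts give continuity at zero. Continuity elsewhere follows by dominated convergence, since $(f_s')^2/f_s\le f*\{(\phi_s')^2/\phi_s\}$, where $\phi_s$ is the $\mathcal N(0,s)$ density.

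Write $M_0(s)=I(G;\varepsilon_1+\sqrt s\,G)$. By the chain rule, $M_0(s+t)=M_0(s)+I(G;Z)$. The last term is the expected Kullback–Leibler divergence of the law of $G$ given $Z$ from $\mathcal N(0,1)$. It is at most $tJ(s)/2$ by the Gaussian logarithmic Sobolev inequality. It is at least $\frac12\mathbb E(\mathbb E[G\mid Z])^2=tJ(s+t)/2$. Hence $M_0=M$. ∎

We have $\int\{\sqrt{f(y-t)}-\sqrt{f(y)}\}^2dy\le t^2J(0)/4$. Therefore the laws of $m$ observations satisfy
$$\|P_\beta-P_{\beta'}\|_{TV}\le C\sqrt m\,\|\beta-\beta'\|_\Sigma.\tag{5}$$

For a probability measure $\nu$ on $\mathbb R^p$, let $W_k(\nu)$ be the span of $k$ leading eigenvectors of $\int bb^Td\nu(b)$, or $\mathbb R^p$ if $k\ge p$. For a subspace $W$, write $x_W=(x^Tb)_{b\in W}$.

**Lemma 2.** *Let $x\sim\mathcal N(0,\Sigma)$, where the largest eigenvalue of $\Sigma$ is at most $\Lambda$. Let $\nu$ be supported on $\{\|b\|_2\le R\}$, and put $W=W_k(\nu)$. If $g$ is $\ell$-Lipschitz and $\Phi(x)=\int g(x^Tb)\,d\nu(b)$, then*
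$$\mathbb E\operatorname{var}(\Phi(x)\mid x_W)\le\Lambda R^2\ell^2/k.$$

**Proof.** For a unit vector $z\perp W$ we have $\int(z^Tb)^2d\nu\le R^2/k$. Thus $\Phi$ is $\ell R/\sqrt k$-Lipschitz along $W^\perp$. The conditional covariance of $x$ given $x_W$ vanishes on $W$ and has norm at most $\Lambda$. The Gaussian Poincaré inequality gives the claim. ∎

**Lemma 3.** *Suppose that we have $m$ observations with error density $f_v$, $v\le1$. Let $\mathcal L$ be a finite list of vectors within bounded $\Sigma$-distance of $\beta$. Without using $f$ or $\Sigma$, one can select $\hat b\in\mathcal L$ such that, with probability at least $1-1/m$,*
$$\|\hat b-\beta\|_\Sigma^2\le\min_{b\in\mathcal L}\|b-\beta\|_\Sigma^2+C\sqrt{\log(2m|\mathcal L|)/m}.$$

**Proof.** Put $e_i(b)=y_i-x_i^Tb$, and maximize the average of $\exp\{-(e_{2i-1}(b)-e_{2i}(b))^2/2\}$. With $s=\|b-\beta\|_\Sigma^2$, the mean of this criterion is
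$$\int|\mathbb Ee^{it\varepsilon_1}|^2e^{-(v+s)t^2}\phi_1(t)\,dt.$$
Its derivative in $s$ is negative and bounded away from zero on bounded intervals. Apply Hoeffding's inequality and a union bound. ∎

## 12. Proofs for Section 7: Sharp bounds for the prediction error

**Proof of Proposition 1.** After a projection we may assume that $\|\hat\beta\|_\Sigma^2\le A$. Fix $\beta\in\mathcal K$ and a small constant $\alpha>0$. Let $g(z)$ be the conditional probability that $\|\hat\beta-\beta\|_\Sigma^2\le r$, given the sample $z$. Let $Sg(z)$ be the mean of $g$ after each observation has been replaced, independently with probability $\alpha$, by a new draw from $P_\beta$. Note that $Sg\ge\alpha^n\mathbb Eg>0$.

Let $\mathbb E_i$ denote integration over observation $i$. The ratio $U_i=Sg/\mathbb E_iSg$ satisfies $U_i\ge\alpha$ and $\mathbb E_iU_i=1$. Since $\log^2t\le t$ for $t\ge1$, we get $\mathbb E_i\log^2U_i\le1+\log^2\alpha$. The Efron–Stein inequality yields
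$$\operatorname{var}(\log Sg)\le n(1+\log^2\alpha).$$
Also $Sg\le1$ and $\mathbb ESg\ge n^{-2/3}$, so $Sg\ge n^{-2/3}/2$ with probability at least $n^{-2/3}/2$. By Chebyshev's inequality, $\mathbb E\log Sg\ge-C_\alpha n^{5/6}$. A second application shows that $Sg\ge e^{-\alpha n}$ with probability $1-o(1)$.

We cannot sample from $P_\beta$, so we change measure. Let $\bar f$ be the probability density proportional to $(f+|f'|)*e^{-|\cdot|}$. The inequality $f(y)\le\int_y^{y+1}(f+|f'|)$ gives $f\le C\bar f$. Moreover, $\bar f(y-t)\le e^{|t|}\bar f(y)$. Hence, for one observation and $Q=\mathcal N(0,\Sigma)\otimes\bar f$,
$$dP_\beta/dQ\le Ce^{|x^T\beta|},\qquad\mathbb E_Q(dP_\beta/dQ)^2\le C_1.$$
Define $S_Q$ as $S$, but with replacements drawn from $Q$. The Cauchy–Schwarz inequality gives
$$(Sg)^2\le(1-\alpha+\alpha C_1)^nS_Qg.$$
Thus $S_Qg\ge e^{-(2+C_1)\alpha n}$ with probability $1-o(1)$.

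Generate $e^{(3+C_1)\alpha n}$ independent $Q$-modifications of the sample, and apply the estimator to each. With probability $1-o(1)$, one of the outputs has squared error at most $r$. Select among the outputs by Lemma 3, using the remaining $\eta n$ observations. The additional error is at most $C\sqrt{\alpha/\eta}+o(1)$, which is below $\eta$ for small $\alpha$. ∎

**Proof of Proposition 2.** *Construction.* A *working model* consists of a finite partition of $\mathbb R$ into intervals with rational endpoints, together with a probability vector $q(t,\cdot)$ on its cells. We require $q$ to be continuous and piecewise linear in $t$, with finitely many rational knots, positive rational values at the knots, and constant tails. Enumerate these countably many models. Write $[y]$ for the cell containing $y$, and $q(t,y)$ for its probability.

Reserve $n^{2/3}$ observations, leaving $m=(1-o(1))n$, and put $k=\lceil\log n\rceil$. For each of the first $k$ working models, each set $\mathcal N_j$, and each $0\le i<m$, form the probability measure
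$$\nu_i(b)\propto\prod_{l\le i}q(x_l^Tb,y_l),\qquad b\in\mathcal N_j.$$
Take a $1/k$-net of the ball of radius $\Lambda R$ in $W_k(\nu_i)$. The union of all these nets has logarithmic cardinality $O(\log^2n)$. Select $\hat\beta$ from it by Lemma 3, using the reserved observations.

Let $s_i$ be the squared $\Sigma$-distance from $\beta$ to $W_k(\nu_i)$. The corresponding projection of $\beta$ has Euclidean norm at most $\Lambda R$. Hence $\|\hat\beta-\beta\|_\Sigma^2$ is at most the smallest of all the $s_i$, plus $o_P(1)$. Since $s_i\le\|\beta\|_\Sigma^2$, the first claim follows.

*Choice of a working model.* Fix $\eta>0$. Let $U\sim\mathcal N(0,s)$ and $U'\sim\mathcal N(0,s')$ be independent. Along refining partitions that generate the Borel sets,
$$I(U;[U'+U+\varepsilon_1]\mid U')\uparrow M(s).$$
Both sides are continuous in $(s,s')$. By Dini's theorem, one partition makes the difference at most $\eta$ for all $s,s'\le\Lambda R^2$.

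The cell probabilities of $t+\varepsilon_1$ are continuous in $t$ and have limits at $\pm\infty$. So there is a working model $q$ on this partition such that their Kullback–Leibler divergence from $q(t,\cdot)$ is at most $\eta$ for all $t$. This model is fixed, and is among the first $k$ for large $n$.

*The entropy bound.* Choose $\beta^*\in\mathcal N_j$ with $\|\beta^*-\beta\|_2=o(1)$, and put
$$Z_i=\log q(x_i^T\beta^*,y_i)-\log\int q(x_i^Tb,y_i)\,d\nu_{i-1}(b).$$
These variables are uniformly bounded, and telescoping gives $\sum_{i\le m}Z_i\le\log|\mathcal N_j|$.

Condition on the first $i-1$ observations and put $W=W_k(\nu_{i-1})$. Replacing $f_v$ by $f$ and $\beta^*$ by $\beta$ changes the conditional mean of $Z_i$ by $o(1)$. By Lemma 2, so does replacing each of the finitely many mixture probabilities by its conditional mean given $x_W$. These conditional means form a probability vector that depends on $x_W$ only. Gibbs' inequality therefore gives, with $y=x^T\beta+\varepsilon_1$,
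$$\mathbb E[Z_i\mid\text{past}]\ge H([y]\mid x_W)-H([y]\mid x)-\eta-o(1)\ge M(s_{i-1})-2\eta-o(1).$$
For the last step, split $x^T\beta$ into its conditional mean $U'$ given $x_W$ and the independent remainder $U$. The $o(1)$ terms are non-random and uniform in $i$. Azuma's inequality now yields $\min_iM(s_i)\le\kappa+2\eta+o_P(1)$. As $\eta$ is arbitrary, the second claim follows. ∎

**Proof of Proposition 3.** Rescale the covariates so that $\Sigma_{jj}=1$; the spectrum remains bounded above and below. Put $L=\log(p/d)$. Fix $\delta>0$ with $(1+2\delta)M(a)<\kappa$, and let $n_1=(1+\delta)n$ and $n_2=(1+2\delta)n$.

Suppose that the claim fails. By Proposition 1, along a subsequence there are a constant $r\in(0,a)$ and a bounded estimator based on $n_1$ observations whose squared error is at most $r$ with probability $1-o(1)$ on $\mathcal B(d,A)$. We construct a prior, and derive incompatible bounds for the mutual information $\mathcal I$ between $\beta$ and $n_2$ observations.

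*The prior.* Fix a small $\eta>0$ and a large integer $K$. For $k\le K$, put
$$d_k=\Big\lfloor(1-\eta)\frac{n_2\,a\,J(ka/K)}{2KL}\Big\rfloor.$$
Then $d_k\asymp d$. For large $K$ and $n$,
$$(1-2\eta)n_2M(a)\le L\sum_kd_k\le n_2M(a)\le Ld.$$
Choose disjoint sets $S_1,\dots,S_K$ of these sizes uniformly at random. Layer $k$ of $\beta$ is supported on $S_k$, with entries $\pm\sqrt{a/(Kd_k)}$ and independent random signs.

Let $b$ be the sum of the first $k$ layers, and let $S=\bigcup_lS_l$. Averaging over the signs and the positions gives
$$\mathbb E\sum_{j\in S}\{(\Sigma b)_j-b_j\}^2\le Cd/p\to0.\tag{6}$$
In particular, $s:=\|b\|_\Sigma^2\to ka/K$ in probability, and $\beta\in\mathcal B(d,A)$ with probability $1-o(1)$.

*Lower bound for $\mathcal I$.* Suppose that the layers above $k$ are given, so that we observe $Xb+\varepsilon$. By Lemma 1, there is $\varphi\in C_c^1$ such that, under $f_{ka/K}$,
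$$\mathbb E\varphi'>0,\qquad(\mathbb E\varphi')^2/\mathbb E\varphi^2\ge(1-\eta/2)J(ka/K).$$
Put $w=\varphi(Xb+\varepsilon)$. Regressing the columns of $X$ on $Xb$ gives
$$Z:=\frac{X^Tw}{\|w\|_2}=\mu\,\Sigma b+Z',\qquad\mu=\frac{w^TXb}{s\|w\|_2}=\sqrt{n_2}\Big(\frac{\mathbb E\varphi'}{\sqrt{\mathbb E\varphi^2}}+o_P(1)\Big).$$
The last equality uses Stein's identity. Given $(\beta,Xb,\varepsilon)$, the vector $Z'$ is centred normal, with coordinate variances at most one.

By the choice of $d_k$, there is $c=c(\eta)>0$ such that $\mu|b_j|\ge(1+3c)\sqrt{2L}$ on $S_k$, with probability $1-o(1)$. Define
$$\hat S=\{j:|Z_j|\ge(1+c)\sqrt{2L}\}.$$
Since $\mu^2=O_P(dL)$ and $L\to\infty$, (6) shows that $|S_k\setminus\hat S|=o_P(d)$. Furthermore,
$$|\hat S|\le\#\{j:|Z_j'|\ge\sqrt{2L}\}+\frac{\mu^2\|\Sigma b\|_2^2}{2c^2L}=O_P(d).$$

Layer $k$ is specified by a subset of $\hat S$, the missing positions and the signs. Outside an event of probability $o(1)$, this leaves $e^{o(dL)}$ possibilities, and there are never more than $e^{O(dL)}$. So the entropy of layer $k$, given the data and the higher layers, is $o(n)$. By the chain rule,
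$$\mathcal I=H(\beta)-o(n)\ge L\sum_kd_k-o(n)\ge(1-2\eta)n_2M(a)-o(n).\tag{7}$$

*Upper bound for $\mathcal I$.* Suppose that a predictor computed from past data has squared error at most a constant $s_1>0$ with probability $1-o(1)$, and always at most a constant $s_2\ge s_1$. We claim that $m\le n_2$ new observations add at most $m\{M(s_1)+\eta\}+o(n)$ to the mutual information.

Put $\bar s=s_1$ on the first event and $\bar s=s_2$ otherwise. Move the predictor along a fixed direction, in steps of a small fixed $\Sigma$-length, until it reaches a point $b'$ with
$$s':=\|b'-\beta\|_\Sigma^2\in[\bar s/(1+\eta),\bar s].$$
Revealing $\bar s$ and the number of steps costs entropy $O(1)$. Given these and the past, compare each new observation with the reference law in which $y$ has conditional density $f_{\bar s}(y-x^Tb')$. Its Kullback–Leibler divergence from this law is
$$M(s')+\mathrm{KL}(f_{s'}\|f_{\bar s})\le M(\bar s)+\eta,$$
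because $f_{s'}\le\sqrt{\bar s/s'}\,f_{\bar s}$. Mutual information is at most the expected divergence from any reference law, which proves the claim.

Apply the claim to the first $n_1$ observations with the predictor $0$ and $s_1=a+\eta$. Apply it to the other $\delta n$ observations with the assumed estimator and $s_1=r$. This gives
$$\mathcal I\le n_1M(a+\eta)+\delta nM(r)+\eta n_2+o(n).$$
Since $M(r)<M(a)$, this contradicts (7) for small $\eta$. ∎

## 13. Proofs for Section 8: The one-step estimator

Condition on a vector $\hat u$ satisfying (2). Consider $m$ further observations and a non-random number $t$. Put
$$h=\theta-t,\quad v=h^2\tau^2,\quad D=Xu,\quad X_\perp=X-D\xi^T,\quad e=\varepsilon+hD.$$
Because $\Sigma u=\tau^2\xi$, the matrix $X_\perp$ is independent of $(D,e)$. Its entries have bounded variances, and $Xb=X_\perp b$ for $b\in\xi^\perp$. Moreover,
$$Y-t\hat D=X_\perp\gamma+e,\qquad\gamma=\beta-t\hat u-hu\in\xi^\perp.\tag{8}$$
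Thus (8) is a regression on $\xi^\perp$ with error density $f_v$. Let $\mathcal F$ be generated by $X_\perp$, $e$ and any external randomization.

**Lemma 4.** *Let $w$ be $\mathcal F$-measurable, with*
$$|w^TXb|\le\lambda_m\|b\|_1\quad\text{for all }b\in\xi^\perp.\tag{9}$$
*On an extended probability space there is a standard normal $G$, independent of $\mathcal F$, such that*
$$\hat D^Tw=h\tau^2\psi_v(e)^Tw+\tau\|w\|_2G+\|w\|_\infty O_P(\sqrt m|h|)+O(\sqrt m/\omega).$$

**Proof.** Since $\hat u-u\in\xi^\perp$, conditions (2) and (9) give $|(\hat D-D)^Tw|\le\sqrt m/\omega$. Given $\mathcal F$, the $D_i$ are independent, and by (4) their means are $h\tau^2\psi_v(e_i)$.

Talagrand's (1996) inequality states that $W_2^2(P,\mathcal N(0,1))\le2\,\mathrm{KL}(P\|\mathcal N(0,1))$, where $W_2$ is the quadratic Wasserstein distance. Apply it to the law of $D_i/\tau$ given $e_i$. We obtain conditionally independent pairs $(D_i,G_i)$, with $G_i$ standard normal given $\mathcal F$, such that
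$$\mathbb E(D_i-\tau G_i)^2\le2\tau^2M(v)\le Ch^2.$$
The sum $\sum_iw_i(D_i-\tau G_i)$ has conditional mean $h\tau^2\psi_v(e)^Tw$ and conditional variance at most $\|w\|_\infty^2O_P(mh^2)$. Take $G=\sum_iw_iG_i/\|w\|_2$, or $G=G_1$ if $w=0$. ∎

**Lemma 5.** *Under the conditions of Proposition 4, the minimizer of (3) based on $m\in[\sqrt n,n]$ observations satisfies $\tilde\theta-\theta=O_P(m^{-1/2})$, uniformly in $m$.*

**Proof.** Fix $t=\theta-h$ with $h=\pm c/\sqrt m$, and let $b_t$ minimize (3) for this $t$. Define
$$\ell_m(b)=\frac1m\sum_i\{\rho(e_i+x_i^T(\gamma-b))-\rho(e_i+x_i^T\gamma)\},\qquad b\in\xi^\perp.$$
For a centred normal $U$, the quantity $\mathbb E\rho(z+U)-\rho(z)$ is non-negative, at most $\mathbb E|U|$, and at least $\mathbb E|U|-1-2|z|$. Consequently,
$$\mathbb E\ell_m(b)\ge c_1\|\gamma-b\|_\Sigma-C_2,$$
with constants $c_1>0$ and $C_2$ that do not depend on $c$ once $n$ is large.

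On the ball $\|b\|_1\le R_1:=(C_2+1)m/\lambda_m$, symmetrization and contraction give
$$\sup_b|\ell_m(b)-\mathbb E\ell_m(b)|=O_P\big(R_1\sqrt{\log(2p)/m}\big)=O_P(1/\omega).$$
The convex function $\ell_m(b)+\lambda_m\|b\|_1/m$ vanishes at zero. With probability $1-o(1)$ it is positive on the boundary of the ball. Hence $\|b_t\|_1\le R_1$ and $\|\gamma-b_t\|_\Sigma\le C$ with probability $1-o(1)$.

Put $w=\rho'(e+X(\gamma-b_t))$. It is $\mathcal F$-measurable, has $\|w\|_\infty\le1$, and satisfies (9) by optimality of $b_t$. The same contraction bound holds on the ball for
$$b\mapsto\frac1m\sum_i\psi_v(e_i)\rho'(e_i+x_i^T(\gamma-b)),$$
because the multipliers are independent of $X_\perp$ and have second moment at most $J(0)$. By (4), the mean of this process is $\mathbb E\rho''(e_1+x_1^T(\gamma-b))$. This is bounded away from zero when $\|\gamma-b\|_\Sigma\le C$. So $\psi_v(e)^Tw\ge c_2m$ with probability $1-o(1)$, where $c_2>0$ does not depend on $c$.

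By Lemma 4, $\hat D^Tw$ has the sign of $h$ with limiting probability arbitrarily close to one when $c$ is large. The criterion (3), minimized over $b$, is convex in $t$ and has subgradient $-\hat D^Tw$. Its minimizers therefore lie between $\theta-c/\sqrt m$ and $\theta+c/\sqrt m$ whenever both signs are correct. ∎

**Proof of Proposition 4.** Condition on the first two parts, and use (8) on the main sample with $t=\tilde\theta$. By Lemma 5, $\sqrt N|h|=O_P(\sqrt F)$.

*The estimated score.* Given the other folds, the residuals in fold $k$ are independent with density $f_{v+s_k}$, where $s_k=\|\hat\gamma_k-\gamma\|_\Sigma^2$. Consider the fold averages of
$$\varphi_l'(\hat e_i),\qquad\varphi_l(\hat e_i)^2,\qquad\psi_v(e_i)\varphi_l(\hat e_i).$$
By Chebyshev's inequality, with probability $1-o(1)$ all of them are within $n^{-1/3}$ of their conditional means, for all $k\le F$ and $l\le\log n$. By (4), the first and third means coincide. By Lemma 1 and Dini's theorem, $\max_{l\le\log n}\int(2\varphi_l'-\varphi_l^2)f_s\to J(s)$ uniformly for bounded $s$. Writing $\hat q=\|w^0\|_2^2/N$, we obtain
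$$\frac{\psi_v(e)^Tw^0}N=\hat a+O_P(n^{-1/3}),\qquad2\hat a-\hat q\ge\frac1F\sum_kJ(v+s_k)-o_P(1)\ge J(r)-o_P(1).\tag{10}$$
The last step uses Markov's inequality, since the $s_k$ are identically distributed and $J$ is bounded.

We have $\hat q\le2\hat a$ and $\|\psi_v(e)\|_2^2=O_P(N)$. Thus (10) and the Cauchy–Schwarz inequality show that $\hat q$, $\hat a$ and $1/\hat a$ are $O_P(1)$. Since $\hat a^2/\hat q\ge2\hat a-\hat q$, we also have
$$\hat q/\hat a^2\le1/J(r)+o_P(1).\tag{11}$$

*The correction.* The vector $w$ from Step 5 is $\mathcal F$-measurable and satisfies (9). Comparison with $b=0$ gives $\|w\|_2\le\|w^0\|_2$ and $\|\hat b\|_1=O_P(N/\lambda_N)$. Gaussian maximal inequalities give
$$\|X_\perp^T\psi_v(e)\|_\infty=O_P(\sqrt{N\log(2p)}),\qquad\|X_\perp\|_\infty=O_P(\sqrt{\log(np)}).$$
Therefore
$$\psi_v(e)^Tw/N=\hat a+O_P(1/\omega),\qquad\|w\|_\infty=O_P(\sqrt N/\omega).\tag{12}$$
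Also, $\|\hat D\|_2^2/N=\tau^2+O_P(1/\omega)$. Insert these bounds in Lemma 4. The term in $h$ cancels the error of $\tilde\theta$, up to $O_P(\sqrt F/\omega)=o_P(1)$ on the scale $\sqrt n$. Hence
$$\sqrt n(\hat T-\theta)=\bar\sigma G+o_P(1),\qquad\bar\sigma^2=\frac{n\|w\|_2^2}{N^2\hat a^2\tau^2},\tag{13}$$
where $G$ is independent of $\bar\sigma$. By (11), $\bar\sigma^2\le V+o_P(1)$. By (12) and the Cauchy–Schwarz inequality, $1/\bar\sigma=O_P(1)$. Finally, $\hat\sigma/\bar\sigma\to1$ in probability. This proves the first assertion.

*Truncation.* For each integer $B\le\log^2n$, split the main sample into $B$ blocks and take the median of the estimators (3) computed on them. By Lemma 5 and Hoeffding's inequality, an interval $I_B$ of radius $C\sqrt{B/n}$ about this median covers $\theta$ with probability at least $1-e^{-B/8}$, given (2).

Take the smallest $B$ for which $\bigcap_{B'\ge B}I_{B'}$ is non-empty. Let $T^0$ be the midpoint of this intersection, projected on a fixed bounded interval containing all possible values of $\theta$. For all $B\le\log^2n$,
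$$P\big(\sqrt n|T^0-\theta|>2C\sqrt B\big)\le C'e^{-B/8}+n^{-2}.$$
So $Z_0=\sqrt n(T^0-\theta)$ has a bounded fourth moment.

Let $\bar T$ be the projection of $\hat T$ on $[T^0-c/\sqrt n,\,T^0+c/\sqrt n]$. In (13) we may replace $\bar\sigma$ by $\sigma_*=\min(\bar\sigma,\sqrt V)$. Then
$$|\sqrt n(\bar T-\theta)-\sigma_*G|\le\min\{2c,o_P(1)\}+(|\sigma_*G-Z_0|-c)_+.$$
If $c=c_n\to\infty$ slowly enough, both terms tend to zero in $L^2$. The variable $\sigma_*G$ has mean zero and variance at most $V$, which completes the proof. ∎

**Proof of Theorem 1.** *Part (b).* Take $F=\omega\to\infty$. If $\Sigma$ is unknown, let it grow so slowly that $F^3s_0\log p=o(\sqrt n)$.

We first check (2) in that case. By Bernstein's inequality, with probability at least $1-p^{-2}$, both $\|\hat\Sigma-\Sigma\|_\infty$ and $\|\hat\Sigma\Theta\xi-\xi\|_\infty$ are at most $\lambda^0$. On this event, $\Delta=\hat z-\Theta\xi$ satisfies
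$$\|\Delta\|_1\le2\sqrt{s_0}\|\Delta\|_2,\qquad\|\Delta\|_2^2/\Lambda\le2\lambda^0\|\Delta\|_1+\lambda^0\|\Delta\|_1^2.$$
Since $s_0\lambda^0\to0$, we get $\|\Delta\|_2\le C\sqrt{s_0}\lambda^0$. Now $|\xi^T\Delta|\le\|\Delta\|_2$ and $\|\Theta\xi\|_1\le\Lambda\sqrt{s_0}$, so $\|\hat u-u\|_1\le Cs_0\lambda^0$. This implies (2).

For each $j\le n$, take a $(j/n)$-net of $\{b:\|b\|_0\le j,\ \|b\|_2^2\le\Lambda A\}$. Let $\mathcal N_j$ be its image under $b\mapsto b-(\xi^Tb)\hat u$, a linear map of bounded norm on the event (2). In Step 3, apply Proposition 2 with these sets to the regression (8) on $\xi^\perp$. We have
$$\gamma=\beta-\theta\hat u+h(\hat u-u),$$
and $\beta-\theta u$ is the $\Sigma$-orthogonal projection of $\beta$ on $\xi^\perp$. Hence $\|\gamma\|_\Sigma^2\le A+o_P(1)$.

Consider any subsequence on which $\kappa_n\to\kappa\in[0,\infty]$. If $\kappa<\infty$, then (A2) forces $d=o(n)$. In that case $\operatorname{dist}(\gamma,\mathcal N_d)=o_P(1)$, and the net can be chosen with
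$$\log|\mathcal N_d|\le d\log(ep/d)+d\log(Cn/d)=(\kappa+o(1))n.$$
If $\kappa=\infty$, then $r_n^*=A$ for large $n$. In both cases Proposition 2 gives $\|\hat\gamma_k-\gamma\|_\Sigma^2\le r_n^*+o_P(1)$. This bound therefore holds along the whole sequence, and Proposition 4 proves (b).

*Part (a).* We use Theorem 2(a), after rescaling $\xi$ by the factor $\tau\asymp1$. Its constant $c$ does not depend on $\mathcal K$, so we may again assume that $\kappa_n\to\kappa$. If $\kappa=0$, take $\mathcal K=\{0\}$. Then $\mathcal K(c)\subset\mathcal B(d,A)$ for large $n$ by (A3), and $r_n^*\to0$.

Let $0<\kappa<\infty$. Conditions (A2) and (A3) give $d\to\infty$, $p/d\to\infty$ and $\|u\|_0=o(d)$. Fix $0<a<A'<A$ with $M(a)<\kappa$, and put $\mathcal K=\mathcal B(d-\|u\|_0,A')$. Then $\mathcal K(c)\subset\mathcal B(d,A)$ for large $n$. Whenever $(1+\delta')M(a)<\kappa$, Proposition 3 gives $\liminf r((1+\delta')n,\mathcal K)\ge a$. Since $M'\ge J(A)/2$ on $[0,A]$, we can take $a\ge\lim r_n^*-C\delta'$. Theorem 2(a) with a sufficiently small $\delta'$, and the uniform continuity of $J$ on $[0,A]$, prove the claim.

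If $\kappa=\infty$, apply the preceding case to a smaller sparsity $d'$ for which $d'\log(ep/d')/n\to M(A)+1$. Such a $d'$ exists because $\log p=o(n)$, and it satisfies (A2) and (A3).

Part (c) follows from (a) and (b). ∎

## 14. Proofs for Section 9: Bounds for general models

After a linear change of coordinates, $\Sigma$ is the identity and $\xi=u$ is a unit vector. The following lemma bounds the Fisher information carried by one observation when $\beta$ is random.

**Lemma 6.** *Let $b\sim\nu$, where $\nu$ is supported on $\{\|b\|_2\le R\}$, and let $y=x^Tb+\varepsilon_1$ with $b$, $x$ and $\varepsilon_1$ independent. With $W=W_k(\nu)$,*
$$\mathbb E\big(\mathbb E[\psi_0(\varepsilon_1)\mid x,y]\big)^2\le\int J\big(\operatorname{dist}^2(b,W)\big)\,d\nu(b)+\delta_k,$$
*where $\delta_k\to0$ as $k\to\infty$, uniformly in $p$ and $\nu$.*

**Proof.** For $g\in L^1(\mathbb R)$, put $\Phi_g(x,y)=\int g(y-x^Tb)\,d\nu(b)$. For each fixed $y$, let $\bar\Phi_g$ be its conditional mean given $x_W$. We claim that
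$$\mathbb E\int|\Phi_g-\bar\Phi_g|\,dy\to0\quad\text{as }k\to\infty,\tag{14}$$
uniformly in $p$ and $\nu$. The left side is a seminorm in $g$ bounded by $2\|g\|_{L^1}$, so it suffices to consider $g\in C_c^1$. On a bounded range of $y$, use Lemma 2. The remaining integral is uniformly small, because $x^Tb$ is normal with variance at most $R^2$ for each $b$. This proves (14).

Let $\psi$ be $\psi_0$ truncated at $\pm B$. Then
$$\mathbb E\big(\mathbb E[\psi(\varepsilon_1)\mid x,y]\big)^2=\mathbb E\int\Phi_{\psi f}^2/\Phi_f\,dy.$$
The same formula with $\bar\Phi$ corresponds to conditioning on $(x_W,y)$. The function $(a_1,a_2)\mapsto a_1^2/a_2$ is Lipschitz on the cone $|a_1|\le Ba_2$. So by (14), the two quantities differ by a term that vanishes as $k\to\infty$. Letting $B\to\infty$ gives the same conclusion for $\psi_0$.

Conditioning on $b$ in addition to $(x_W,y)$ can only increase the second moment. Given $b$ and $x_W$, the response is a known constant plus $\varepsilon_1$ plus an independent normal variable of variance $\operatorname{dist}^2(b,W)$. The first identity in (4) completes the proof. ∎

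**Proof of Theorem 2(a).** Fix $\eta\in(0,\delta)$ and put $r=\{r((1+\delta)n,\mathcal K)-4\eta\}_+$.

*A prior under which prediction fails.* Suppose first that $r>0$. Let $\mathcal K'\subset\mathcal K$ be a finite $1/n$-net. For large $n$, no estimator based on $n$ observations has squared error at most $r+2\eta$ with probability at least $n^{-2/3}$ everywhere on $\mathcal K'$. Otherwise Proposition 1 and (5) would give $r((1+\delta)n,\mathcal K)\le r+3\eta+o(1)$.

By the minimax theorem for a finite parameter set, there is a prior on $\mathcal K'$ under which every estimator has this accuracy with probability at most $n^{-2/3}$. Some slab $\{|u^T\beta-\theta_0|\le n^{-3/5}\}$ has prior mass at least $n^{-3/5}/C$. Condition the prior on this slab, and then move each point along $u$ to the hyperplane $u^T\beta=\theta_0$. Call the result $\pi$. By (5), every estimator satisfies
$$P_\pi(\|\hat\beta-\beta\|_2^2\le r+\eta)\le Cn^{-1/15}+Cn^{-1/10}\to0.\tag{15}$$
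If $r=0$, let $\pi$ be the point mass at any point of $\mathcal K$, and let $\theta_0$ be the value of $u^T\beta$ there.

*The information in the mixture.* Consider the one-parameter family $\int P_{\beta+tu/\sqrt n}\,d\pi(\beta)$. Put $D=Xu$, $X_\perp=X-Du^T$ and $Y^0=X_\perp\beta+\varepsilon$, so that $Y=Y^0+(\theta_0+t/\sqrt n)D$. The score is the conditional mean of the score with $\beta$ observed, namely
$$n^{-1/2}D^T\,\mathbb E[\psi_0(\varepsilon)\mid X_\perp,Y^0].$$
The vector $D$ is independent of $(X_\perp,Y^0)$, and the observations are exchangeable. Hence the Fisher information does not depend on $t$, and equals
$$\mathcal J_n=\mathbb E\big(\mathbb E[\psi_0(\varepsilon_n)\mid X,Y]\big)^2,$$
computed at $t=0$.

We claim that $\mathcal J_n\le J(r)+o(1)$. For $r=0$ this is Jensen's inequality. For $r>0$, let $\nu$ be the posterior given the first $n-1$ observations, and put $W=W_k(\nu)$ with $k$ fixed. Lemma 6 gives
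$$\mathcal J_n\le J(r)+J(0)\,P_\pi\big(\operatorname{dist}^2(\beta,W)\le r\big)+\delta_k.$$
The ball of radius $\sqrt A+1$ in $W$ has a $\sqrt\eta$-net whose cardinality is bounded independently of $n$. Use a uniformly chosen point of this net as an estimator in (15). It follows that the probability in the last display tends to zero. Letting $k\to\infty$ proves the claim.

*Conclusion.* The van Trees inequality (Gill and Levit, 1995), with the squared-cosine prior on $|t|\le c-1$, shows that every estimator of $t$ has average squared error at least
$$\{\mathcal J_n+C_0/(c-1)^2\}^{-1},$$
where $C_0$ is an absolute constant. Apply this to the projection of $\sqrt n(T-\theta_0)$ on $[-c,c]$. Its squared error is at most $\min\{n(T-\theta)^2,4c^2\}$, and all parameters involved belong to $\mathcal K(c)$. Since $J$ is uniformly continuous and bounded away from zero on $[0,A]$, choosing $\eta$ small and $c$ large proves (a). ∎

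**Proof of Theorem 2(b).** Put $r=r((1-\delta)n,\mathcal K)+\eta$ for a small $\eta>0$. Proposition 1 provides a bounded predictor, based on $(1-\delta/2)n$ observations, whose squared error is at most $r$ with probability $1-o(1)$ on $\mathcal K$. Use Section 8.1 with $\hat u=u$, $\omega=\log n$, and a fixed $F$ satisfying $(F-1)/(F+2)\ge1-\delta/2$.

In Step 3, draw an independent standard normal vector $D'$ and form
$$X'=X_\perp+D'u^T,\qquad Y'=(Y-\tilde\theta D)+\tilde\theta D'.$$
Apply the predictor to these data outside fold $k$, and project its output on $u^\perp$ to obtain $\hat\gamma_k$. This respects the restriction in Step 3.

Let the true parameter be $\beta_0+tu/\sqrt n$, with $\beta_0\in\mathcal K$ and $|t|\le c$. With $h=\theta-\tilde\theta$,
$$Y'=X'\beta_0+(t/\sqrt n-h)D'+hD+\varepsilon.$$
Given the second part of the sample, the coefficients of $D'$ and $D$ are non-random, and they are $O_P(n^{-1/2})$ by Lemma 5. A regression on these two covariates is locally asymptotically normal, because $f$ has finite Fisher information. So the law of the data is contiguous to the law in which both coefficients vanish. The distribution of the likelihood ratio does not involve $\beta_0$, so the contiguity is uniform.

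Since $\gamma$ is the projection of $\beta_0$ on $u^\perp$, we conclude that $\|\hat\gamma_k-\gamma\|_2^2\le r$ with probability $1-o(1)$. Proposition 4 gives
$$\sup_{\beta\in\mathcal K(c)}n\mathbb E_\beta(\bar T-\theta)^2\le\frac{1+2/F}{J(r)}+o(1).$$
Choosing $F$ large and $\eta$ small proves (b). ∎
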